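\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{step}{Step}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\DT}{\mathcal{DT}}
\newcommand{\BPS}{\mathbb{S}}
\newcommand{\hh}{\mathsf{h}}
\newcommand{\ee}{\mathsf{e}}
\newcommand{\nn}{\mathsf{n}}
\newcommand{\EE}{\mathsf{E}}
\newcommand{\FF}{\mathsf{F}}
\newcommand{\MF}{\mathrm{MF}}
\newcommand{\MFq}{\mathrm{MF}_{\mathrm{qc}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
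\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\pr}{pr}

\title[Nakajima operators in categorical DT theory]{Nakajima operators in the
categorical Donaldson--Thomas theory of $\mathbb{C}^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The categorical Hall algebra of $\C^3$ acts by creation functors on the
Donaldson--Thomas categories of the Hilbert schemes of points of $\C^3$. We
determine how these functors commute with their adjoints, for operators of
arbitrary length. For each rational slope, the quasi-BPS categories of
P\u{a}durariu--Toda satisfy a categorical Heisenberg relation, and an
annihilation functor commutes with a creation functor when its slope is larger
by less than one. As a consequence, quasi-BPS categories are the categories of
highest weight objects.

These results follow from a categorical form of the Drinfeld double relation,
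which we prove for every framed quiver with potential and all objects of its
categorical Hall algebra. It applies in particular to the derived categories of
all Nakajima quiver varieties.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Nakajima operators and Hilbert schemes of points}
By the theorem of Nakajima and Grojnowski \cite{Na,Gro}, the cohomology of the
Hilbert schemes of points on a surface is a Fock space, and G\"ottsche's product
formula is its character. For $\C^3$ the corresponding product is MacMahon's
function. P\u{a}durariu and Toda \cite{PT1} lifted it to a semiorthogonal
decomposition of the \emph{DT category}
\[
\DT(n):=\MF(N(n),\Tr Z[X,Y]).
\]
Here $N(n)$ is the non-commutative Hilbert scheme, which parametrizes
$n$-dimensional $\C\langle x,y,z\rangle$-modules with a cyclic vector. The
critical locus of the function is $\mathrm{Hilb}(\C^3,n)$.

The summands are Hall products of the \emph{quasi-BPS categories}
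$\BPS(a)_w\subset\MF(\X(a),\Tr Z[X,Y])$, where $\X(a)$ is the stack of all
$a$-dimensional modules. The factors are ordered by their \emph{slopes} $w/a$,
which lie in an interval of length one. In the language of Fock spaces, this
describes ordered products of creation operators applied to the vacuum. The
purpose of this paper is to supply the annihilation operators and the
commutation relations.

Let $N(n,a)$ be the smooth variety of exact sequences
\[
0\to T\to V'\to V\to0,\qquad V'\in N(n+a),\quad V\in N(n).
\]
It has maps $p\colon N(n,a)\to N(n+a)$ and $q\colon N(n,a)\to N(n)\times\X(a)$.
Let $\D(n)$ be the ind-completion of $\DT(n)$. A matrix factorization $G$ on
$\X(a)$ defines a functor
\begin{equation}\label{normalized}
\EE_G\colon\D(n)\to\D(n+a),\quad
M\mapsto p_*\big(q^*(M\boxtimes G)\otimes\det(T^\vee\otimes V)\big).
\end{equation}
We write $\FF_G$ for its right adjoint. The ind-completion is needed because
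$\C^3$ is not compact.

\subsection{Heisenberg relations for quasi-BPS categories}
Our first result is an analogue of Nakajima's relations in dimension three.

\begin{thm}\label{thm:heis}
Let $G\in\BPS(a)_{\mu a}$ and $B\in\BPS(b)_{\nu b}$. The following hold on
$\D(n)$ for every $n\geq0$.
\begin{enumerate}
\item If $\mu<\nu<\mu+1$, then $\FF_B\EE_G\cong\EE_G\FF_B$.
\item If $\mu=\nu$, then $\FF_B\EE_G$ has a finite filtration with one factor
for each $0\leq s\leq\min(a,b)$ such that $\mu s\in\mathbb{Z}$. This factor is
the normally ordered product obtained by contracting the components of length
$s$ in the coproducts of $G$ and $B$, see \eqref{contraction}.
\item In particular, if $G,B\in\BPS(d)_w$ and $\gcd(d,w)=1$, there is an exact
triangle of functors
\[
\RHom(B,G)\otimes\mathrm{id}\to\FF_B\EE_G\to\EE_G\FF_B.
\]
\end{enumerate}
\end{thm}

Thus each rational number gives a categorical Heisenberg action on all of
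$\bigoplus_n\D(n)$. Quasi-BPS categories are defined by weight conditions on the
stack $\X(n)$. The relations give a description in terms of $\DT(n)$ and its
annihilation functors. Let $\mathbf{1}\in\DT(0)$ be the structure sheaf of the
point.

\begin{cor}\label{cor:hw}
Let $n\geq1$ and $\mu=w/n$. An object $M\in\DT(n)$ is a direct summand of
$\EE_G(\mathbf1)$ for some $G\in\BPS(n)_w$ if and only if $\FF_BM=0$ for every
quasi-BPS object $B$ whose slope lies in $(\mu,\mu+1)$.
\end{cor}

\subsection{The Drinfeld double relation}
Theorem~\ref{thm:heis} is deduced from a relation which needs no condition on
$G$, $B$ or the quiver. Let $(Q,W)$ be any framed quiver with potential, and let
$\D(n)$ be the category of quasi-coherent factorizations on the moduli space of
stable framed representations. Objects $G$ and $B$ of the categorical Hall
algebras for $W$ and $-W$ define a raising functor $E_G$ and a lowering functor
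$F_B$.

\begin{thm}[Theorem~\ref{thm:main}]\label{thm:intro}
There is a functor $Z$ with two finite filtrations. The last factor of the first
is $E_GF_B$, and the last factor of the second is $F_BE_G$. The other factors are
explicit functors of the same two types and of smaller length. They are built
from the coproducts of $G$ and $B$ and from tautological bundles.
\end{thm}

In Sweedler notation, the factors are the terms on the two sides of
\[
\sum E_{G_2}\circ\big(G_1,B_1\big)_{\Psi^+}\circ F_{B_2}
=\sum F_{B_1}\circ\big(G_2,B_2\big)_{\Psi^-}\circ E_{G_1}.
\]
Here $(-,-)_{\Psi^\pm}$ is the Hall pairing with a Cartan current inserted. This
is the form of the defining relation of a Drinfeld double. No torus action,
localization or generation in length one is used. For framed tripled quivers
the theorem concerns derived categories of Nakajima quiver varieties, see
Example~\ref{ex:nakajima}.

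\subsection{Relation with earlier work}
The MacMahon module of the quantum toroidal algebra was introduced in
\cite{FJMM}. Actions of doubles on critical cohomology and K-theory are studied
in \cite{RSYZ,VV,COZZ}, and slope subalgebras in \cite{Ne}.

For categories, Hall algebras of quivers with potential and their raising
functors are due to P\u{a}durariu \cite{Pa}. A coproduct on the quasi-BPS
categories of $\C^3$ is constructed in \cite{PT2}, and left and right actions of
two-dimensional categorical Hall algebras in \cite{DPS}. Commutation relations
are known for Kac--Moody generators on quiver varieties \cite{CKL}, and for
Heisenberg generators on Hilbert schemes of surfaces by way of the McKay
correspondence \cite{CL,Kr}. The closest results are those of Zhao \cite{Zh} for
Hilbert schemes of surfaces and of Marian--Negu\c{t} \cite{MN} for Quot schemes
of curves, where the commutator of two operators of length one is computed. The
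hope of recovering a categorification of the elliptic Hall algebra from that of
its positive half is mentioned in \cite{BLM}.

The proof combines two known ideas. Counting pairs of submodules by their
relative position underlies Green's formula \cite{Gr} and Kapranov's work on
Heisenberg doubles \cite{Ka}. Bounding the weights of local cohomology along
unstable strata is the method of Teleman \cite{Te} and Halpern-Leistner
\cite{HL}. We apply both to a single functor.

\subsection{What is not proved}
Our results fall short of the McKay correspondence for $\C^3$ proposed in
\cite{PT1}: we do not compute the complex $\RHom(B,G)$ in
Theorem~\ref{thm:heis}(3). We do not treat compact Calabi--Yau threefolds. The
relations are isomorphisms and filtrations of functors, and we give no
presentation of the natural transformations between them.

\subsection{Structure of the paper}
Section~\ref{sec:prelim} fixes notation and constructs some standard
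filtrations. Theorem~\ref{thm:intro} is proved in Section~\ref{sec:double}.
Theorem~\ref{thm:heis} and Corollary~\ref{cor:hw} are proved in
Section~\ref{sec:bps}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Matrix factorizations}
All stacks are smooth, of finite type over $\C$, and have affine diagonal. For a
function $w$ on a stack $\Y$, let $\MF(\Y,w)$ and $\MFq(\Y,w)$ be the
dg-categories of coherent and of quasi-coherent factorizations. The first
compactly generates the second.

We use the standard formalism of \cite{Pr,BFK,EP}, with \cite{DG} for
non-representable pushforwards. Pullbacks, pushforwards and tensor products are
derived and commute with colimits. They satisfy the projection formula, and base
change for flat or transversal cartesian squares. The category
$D_{\mathrm{qc}}(\Y)$ acts on $\MFq(\Y,w)$ by tensor product. We omit pullbacks
along evident projections.

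\subsection{Filtrations}
A \emph{filtration} of an object $K$ is a diagram
$(K_\alpha)_{\alpha\leq\alpha_0}$ indexed by an ordinal and continuous at limit
ordinals, with $K_0=0$ and $K_{\alpha_0}=K$. Its \emph{factors} are the cones of
$K_\alpha\to K_{\alpha+1}$. The same definition applies to continuous functors.
Filtrations are preserved by continuous exact functors, and can be refined using
filtrations of the factors. A filtration with finitely many non-zero factors is
a finite sequence of exact triangles, and we call it \emph{finite}.

\begin{lemma}\label{lem:filt}
\begin{enumerate}
\item Let $i_s\colon\Y_s\to\Y$ be a finite stratification by smooth substacks
with normal bundles $\mathcal{N}_s$, ordered so that initial unions are closed.
Then the identity of $\MFq(\Y,w)$ has a filtration with factors
\[
i_{s*}\big(i_s^*(-)\otimes\det\mathcal{N}_s\otimes\Sym^k\mathcal{N}_s\big)
[-\rk\mathcal{N}_s],\qquad k\geq0.
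\]
\item If $f$ is an affine bundle modelled on a vector bundle $\ee$, then
$f_*\OO$ has a filtration with factors $\Sym^k\ee^\vee$. If $f$ is a gerbe
banded by a vector bundle $\hh$, then $f_*\OO$ has a filtration with factors
$\Lambda^k\hh^\vee[-k]$.
\item Let $\rho\colon\mathcal{S}=[\ee/\hh]\to\Y$ be the vector bundle stack of a
map of bundles $\hh\to\ee$. Then the identity of $\MFq(\mathcal{S},\rho^*w)$ has
a filtration with factors
\[
\rho^*\big(\rho_*(-)\otimes\Lambda^j\ee^\vee\otimes\Sym^k\hh^\vee\big)[j],
\qquad j,k\geq0.
\]
\item Let $K=(\Lambda^\bullet R^\vee,\iota_\sigma+\theta\wedge)$ be the Koszul
factorization of a section $\sigma$ and a cosection $\theta$ of a bundle $R$.
Suppose that $\sigma$ is a regular section of a subbundle $R'$, with zero locus
$\Z$. Then $K$ has a finite filtration with factors
$\OO_\Z\otimes\Lambda^j(R/R')^\vee[j]$.
\end{enumerate}
\end{lemma}

\begin{proof}
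(1) Filter $\OO_\Y$ by local cohomology along the strata, and filter each local
cohomology sheaf by the order of pole. Then tensor with the given object.

(2) For the affine bundle, filter functions by degree. For the gerbe, use
truncations and $R^kf_*\OO=\Lambda^k\hh^\vee$.

(3) The identity has kernel $\Delta_*\OO$ on
$\mathcal{S}\times_\Y\mathcal{S}$. The diagonal is the base change of the zero
section along the difference map, which is smooth. Factor the zero section as
$\Y\to\ee\to[\ee/\hh]$. Apply the Koszul resolution to the first map, and (2) to
the second, which is an $\hh$-torsor. This filters $\Delta_*\OO$ by the
pullbacks of $\Lambda^j\ee^\vee\otimes\Sym^k\hh^\vee[j]$. We conclude by flat
base change.

(4) The operator $\theta\wedge$ has degree $-1$, so it preserves the truncations
$\tau_{\leq-j}$ of the complex $(\Lambda^\bullet R^\vee,\iota_\sigma)$. The
factorization $\tau_{\leq-j}/\tau_{\leq-j-1}$ maps onto the $j$-th Koszul
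homology, with contractible kernel. That homology is
$\OO_\Z\otimes\Lambda^j(R/R')^\vee$.
\end{proof}

\subsection{Framed quivers}
Let $Q$ be a finite quiver with vertex set $I\sqcup\{\infty\}$ and no loop at
$\infty$. Let $r_i$ and $r_i'$ be the numbers of arrows $\infty\to i$ and
$i\to\infty$. A representation is \emph{unframed} if it is zero at $\infty$, and
\emph{framed} if it equals $\C$ there. A framed representation is \emph{stable}
if it is generated by its component at $\infty$.

For $n\in\mathbb{N}^I$, let $\X(n)$, $\X^f(n)$ and $N(n)\subset\X^f(n)$ be the
stacks of unframed, framed and stable representations. The last one is a smooth
variety. Fix a potential $W$. We also write $W$ for its trace on any of these
stacks. This function is additive in exact sequences.

For representations $S,T$, at least one of them unframed, put
\[
\hh(S,T):=\bigoplus_{i\in I}\Hom(S_i,T_i),\qquad
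\ee(S,T):=\bigoplus_{i\to j}\Hom(S_i,T_j),
\]
where the second sum is over all arrows of $Q$. Then $\RHom(S,T)$ is the complex
$\hh(S,T)\to\ee(S,T)$, and extensions of $S$ by $T$ form the vector bundle stack
$[\ee(S,T)/\hh(S,T)]$. Set
\[
\langle S,T\rangle:=\rk\ee(S,T)-\rk\hh(S,T).
\]
For $s,t\in\mathbb{N}^I$, the number $\langle s,t\rangle$ refers to unframed
representations of these dimensions.

If $V$ is stable and $T$ is unframed, then $\Hom(V,T)=0$. Hence
\[
\nn(V,T):=\ee(V,T)/\hh(V,T)
\]
is a vector bundle on $N(n)\times\X(a)$. Its total space $\HH(n,a)$ parametrizes
exact sequences $0\to T\to V'\to V\to0$ with $V$ stable. We have maps
\[
N(n)\times\X(a)\xleftarrow{\ q\ }\HH(n,a)\xrightarrow{\ p\ }\X^f(n+a).
\]
The open substack $N(n,a):=p^{-1}N(n+a)$ is a smooth variety, proper over
$N(n+a)$. We keep the letters $p,q$ for the restrictions, and write $v$ for the
projection to $N(n)$.

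\subsection{Raising and lowering functors}\label{sub:EF}
Put $\D(n):=\MFq(N(n),W)$. Let $G\in\MF(\X(a),W)$ and $B\in\MF(\X(b),-W)$. Using
the varieties $N(n,a)$ and $N(n-b,b)$, define
\begin{align*}
E_G&\colon\D(n)\to\D(n+a),&M&\mapsto p_*(v^*M\otimes G),\\
F_B&\colon\D(n)\to\D(n-b),&M&\mapsto v_*(p^*M\otimes B).
\end{align*}

Let $\X(a,a')$ be the stack of exact sequences of unframed representations whose
first and last terms have dimensions $a$ and $a'$. It has maps
\[
\X(a)\times\X(a')\xleftarrow{\ \rho\ }\X(a,a')\xrightarrow{\ \pi\ }\X(a+a'),
\]
and the Hall product is $G*G'=\pi_*\rho^*(G\boxtimes G')$. The variety of
two-step flags is
\[
N(n+a',a)\times_{N(n+a')}N(n,a')=N(n,a+a')\times_{\X(a+a')}\X(a,a'),
\]
and in each fibre product the first factor is smooth over the base. As in
\cite{Pa}, base change gives
\begin{equation}\label{assoc}
E_GE_{G'}\cong E_{G*G'},\qquad F_{B'}F_B\cong F_{B*B'}.
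\end{equation}

We also need composites in which the two kernels are coupled. Let $C$ be a
quasi-coherent factorization on $\X(a)\times N(m)\times\X(b)$ of the function
$W|_{\X(a)}-W|_{\X(b)}$. Define
\[
EF_C\colon\D(m+b)\to\D(m+a)
\]
as the integral transform along $N(m,a)\times_{N(m)}N(m,b)$ with kernel $C$.
Next, let $t_a\colon N(m-a,a)\to\X(a)\times N(m)$ send a sequence to $(T,V')$,
and define
\[
FE_C\colon\D(m-a)\to\D(m-b),\quad
M\mapsto v_*t_b^*\pr_*(C\otimes t_{a*}v^*M),
\]
where $\pr$ forgets $\X(a)$. For $C=G\boxtimes\mathcal{V}\boxtimes B$, these
functors are $E_G\circ(\mathcal{V}\otimes-)\circ F_B$ and
$F_B\circ(\mathcal{V}\otimes-)\circ E_G$.

\subsection{Coproducts and weights}
Let $0\leq s\leq a$. For a factorization $G$ on $\X(a)$, define quasi-coherent
factorizations on $\X(s)\times\X(a-s)$ by
\[
\Res_s^\pm G:=\rho_*\pi^*G.
\]
For the sign $+$ we use $\X(s,a-s)$, so that the representation $S$ of dimension
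$s$ is the subobject. For the sign $-$ we use $\X(a-s,s)$, so that $S$ is the
quotient.

On a product with a factor $\X(s)$, \emph{weight} always refers to the group
$\C^*$ which acts on $S$ by scalars. Factorizations split into weight
components, and pushforward along $\X(s)$ kills those of non-zero weight.

Up to direct summands, each object of $\MF(\X(a),\pm W)$ has underlying sheaf
$\OO\otimes\Gamma$ for a finite dimensional representation $\Gamma$ of
$GL(a)=\prod_iGL(a_i)$.

\begin{lemma}\label{lem:res}
Let $G$ have underlying sheaf $\OO\otimes\Gamma$. Suppose that its restriction
$G|$ to $\X(s)\times\X(a-s)$ has weights in $[k_-,k_+]$. Then $\Res^+_sG$ has
weights $\leq k_+$, and $\Res^-_sG$ has weights $\geq k_-$. The component of
weight $k_\pm$ of $\Res^\pm_sG$ is that of $G|$.
\end{lemma}

\begin{proof}
We treat the sign $+$; the other follows by inverting the cocharacter. The stack
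$\X(s,a-s)$ is the quotient of a space of block triangular matrices by a
parabolic group, and both have non-negative weights. So the differential of
$\pi^*G$ preserves the subsheaves $\OO\otimes\Gamma^{\geq k}$, and the factors
of this filtration are the pullbacks $\rho^*(G|)_k$ of the weight components.
Therefore $\Res_s^+G$ is filtered by the objects $(G|)_k\otimes\rho_*\OO$.

Let $T'$ denote the quotient representation. By Lemma~\ref{lem:filt}(2), the
complex $\rho_*\OO$ is filtered by
$\Sym^i\ee(T',S)^\vee\otimes\Lambda^j\hh(T',S)^\vee[-j]$, which has weight
$-i-j$. The claims follow.
\end{proof}

\section{A categorical Drinfeld double relation}\label{sec:double}

\subsection{Main theorem}
Let $S$ and $V$ be the universal representations on $\X(s)\times N(m)$. We
define two families of shifted vector bundles on this stack. The family
$\Psi^+_s$ consists of
\begin{multline}\label{psiplus}
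\det\hh(S,V)\otimes\Sym^i\hh(S,V)\otimes\Lambda^j\ee(S,V)^\vee\\
\otimes\Sym^k\ee(V,S)^\vee\otimes\Lambda^l\hh(V,S)^\vee\,[\,j-l-\rk\hh(S,V)\,]
\end{multline}
for $i,j,k,l\geq0$. The family $\Psi^-_s$ consists of
\begin{multline}\label{psiminus}
\det\nn(V,S)\otimes\Sym^i\nn(V,S)\otimes\Lambda^j\ee(S,V)^\vee\\
\otimes\Sym^k\hh(S,V)^\vee\,[\,j-\rk\nn(V,S)\,]
\end{multline}
for $i,j,k\geq0$. The weights of \eqref{psiplus} and \eqref{psiminus} are
respectively
\begin{equation}\label{weights}
\langle S,V\rangle-i-(\rk\ee(S,V)-j)-k-l
\qquad\text{and}\qquad
\langle V,S\rangle+i+j+k.
\end{equation}

Fix $n\in\mathbb{N}^I$, $G\in\MF(\X(a),W)$ and $B\in\MF(\X(b),-W)$, and put
$n':=n+a-b$. For $0\leq s\leq a,b$ and $\psi\in\Psi^\pm_s$, set
\[
C^\pm_s(\psi):=\pr_*\big(\Res^\pm_sG\otimes\Res^\pm_sB\otimes\psi\big),
\]
where $\pr$ forgets the common factor $\X(s)$. This is a factorization on
$\X(a-s)\times N(m)\times\X(b-s)$. We take $m=n-b+s$ for the sign $+$, and
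$m=n+a-s$ for the sign $-$. A moduli space is understood to be empty if its
dimension vector has a negative entry.

\begin{thm}\label{thm:main}
There is a continuous functor $Z\colon\D(n)\to\D(n')$ with two finite
filtrations. The factors of the first are the functors $EF_{C^+_s(\psi)}$, and
the factors of the second are the functors $FE_{C^-_s(\psi)}$. Here
$0\leq s\leq a,b$ and $\psi\in\Psi^\pm_s$, and the factors appear in order of
decreasing $\sum_is_i$. In particular, $s=0$ gives morphisms
\[
E_GF_B\longleftarrow Z\longrightarrow F_BE_G
\]
whose fibres are filtered by the factors with $s\neq0$.
\end{thm}

All constructions in the proof commute with rescaling the arrows of $Q$. So the
theorem also holds for torus equivariant and for graded factorizations, if the
bundles $\ee$ are given their natural equivariant structures.

\subsection{Proof of Theorem~\ref{thm:main}}
Replace $N(n,a)$ and $N(n',b)$ by $\HH(n,a)$ and $\HH(n',b)$ in the definitions
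of $E_G$ and $F_B$. This gives functors
\[
\D(n)\xrightarrow{\ \widetilde{E}_G\ }\MFq(\X^f(n+a),W)
\xrightarrow{\ \widetilde{F}_B\ }\D(n'),
\]
and we set $Z:=\widetilde{F}_B\widetilde{E}_G$. Informally, $Z$ integrates over
framed representations $V'$ with two subrepresentations $T,U$ such that $V'/T$
and $V'/U$ are stable. We stratify once by the subrepresentation generated at
$\infty$, and once by $T\cap U$.

Write $\X^f(n+a)=R/GL(n+a)$, where $R$ is the vector space of representations of
$Q$ on a fixed graded space $V'$. For a graded subspace $A\subset V'$, let
$R_A\subset R$ consist of the representations which preserve $A$. Choosing a
basis adapted to two subspaces, one finds
\begin{equation}\label{twosub}
R/(R_{A}+R_{A'})=\bigoplus_{i\to j}\Hom\big((A\cap A')_i,(V'/(A+A'))_j\big).
\end{equation}

\begin{step}
The functor $Z$ has a filtration with factors $FE_{C_s^-(\psi)}$.
\end{step}

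\begin{proof}
Let $i_s\colon\mathcal{S}_s\to\X^f(n+a)$ be the locus where the
subrepresentation $V\subset V'$ generated at $\infty$ has dimension $m=n+a-s$.
These loci are the Harder--Narasimhan strata \cite{Re}. The stratum
$\mathcal{S}_s$ is the stack of exact sequences $0\to V\to V'\to S\to0$ with $V$
stable. So it is the vector bundle stack
\[
\rho\colon\mathcal{S}_s=[\ee(S,V)/\hh(S,V)]\to\X(s)\times N(m),
\]
and its normal bundle is $\rho^*\nn(V,S)$. By parts (1) and (3) of
Lemma~\ref{lem:filt}, the identity of $\MFq(\X^f(n+a),W)$ has a filtration with
factors
\begin{equation}\label{identity}
i_{s*}\rho^*\big(\psi\otimes\rho_*i_s^*(-)\big),\qquad\psi\in\Psi^-_s.
\end{equation}
We insert this filtration between $\widetilde{F}_B$ and $\widetilde{E}_G$.

Consider a point $T\subset V'$ of $\HH(n,a)$ lying over $\mathcal{S}_s$. Since
$V'/T$ is stable, we have $T+V=V'$. In particular $s\leq a$. By \eqref{twosub}
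we get $R_T+R_V=R$, so $p$ is transversal to $i_s$. Moreover, $V'$ is the
pushout of $T$ and $V$ along $T\cap V$. Hence
\[
\HH(n,a)\times_{\X^f(n+a)}\mathcal{S}_s=N(n,a-s)\times_{\X(a-s)}\X(a-s,s).
\]
Transversal base change, followed by flat base change for the right hand side,
gives
\[
\rho_*i_s^*\widetilde{E}_G(M)\cong
\pr_*\big(\Res^-_sG\otimes t_{a-s\,*}v^*M\big),
\]
where $\pr$ forgets $\X(a-s)$. The same argument applies to $\HH(n',b)$. For a
factorization $P$ on $\X(s)\times N(m)$, it gives
\[
\widetilde{F}_B\,i_{s*}\rho^*(P)\cong
v_*t_{b-s}^*\pr_*\big(\Res^-_sB\otimes P\big),
\]
where $\pr$ now forgets $\X(s)$. Combining the two formulas, the factor
\eqref{identity} contributes $FE_{C^-_s(\psi)}$ to $Z$.
\end{proof}

\begin{step}
The functor $Z$ has a filtration with factors $EF_{C_s^+(\psi)}$.
\end{step}

\begin{proof}
The identity of $\MFq(\X^f(n+a),W)$ is given by the structure sheaf of the
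diagonal in $(R\times R)/GL(n+a)$. This is isomorphic to the Koszul
factorization $K$ with
\[
\sigma=\phi_2-\phi_1,\qquad
\theta=\int_0^1dW\big((1-t)\phi_1+t\phi_2\big)\,dt.
\]
By flat base change, $Z$ is the integral transform with kernel
$G\otimes B\otimes K$ along the smooth stack
\[
\Y:=\HH(n,a)\times_{BGL(n+a)}\HH(n',b).
\]
A point of $\Y$ consists of graded subspaces $T,U\subset V'$ of dimensions $a,b$
and of representations $\phi_1\in R_T$, $\phi_2\in R_U$ with stable quotients.
Thus $\Y$ is open in the vector bundle $R_T\oplus R_U$ over the quotient of a
product of Grassmannians by $GL(n+a)$.

Let $\Y_s\subset\Y$ be the locus where $T\cap U$ has dimension $s$. On it, put
\[
S:=T\cap U,\quad T':=T/S,\quad U':=U/S,\quad V:=V'/(T+U).
\]
Then $V$ has dimension $m=n-b+s$. The stratum $\Y_s$ is the preimage of an orbit
in the product of Grassmannians, so it is smooth with normal bundle $\hh(S,V)$.

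On $\Y_s$, the section $\sigma$ is given by the surjection of bundles
$R_T\oplus R_U\to R_T+R_U$. It is therefore a regular section of $R_T+R_U$, and
its zero locus $\Z_s$ is open in the bundle $R_T\cap R_U$. By \eqref{twosub} we
have $R/(R_T+R_U)=\ee(S,V)$. Apply parts (1) and (4) of Lemma~\ref{lem:filt}. We
obtain a filtration of $Z$ whose factors are the transforms along the stacks
$\Z_s$ with kernels
\begin{equation}\label{kernel}
G\otimes B\otimes\det\hh(S,V)\otimes\Sym^i\hh(S,V)\otimes
\Lambda^j\ee(S,V)^\vee[\,j-\rk\hh(S,V)\,].
\end{equation}

Choose a splitting $V'=S\oplus T'\oplus U'\oplus V$. An element of $R_T\cap R_U$
consists of the four diagonal blocks and the blocks
\[
T'\to S,\quad U'\to S,\quad V\to T',\quad V\to U',\quad V\to S.
\]
The stabilizer of $(T,U)$ has the same shape, and the stability conditions do
not involve $S$. In the stabilizer, the last block is a normal subgroup
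$\hh(V,S)$, which changes only the last block $\ee(V,S)$ of a representation.

Deleting the last block from the space and from the group produces the stack
\[
\Z_s':=\big(\X(s,a-s)\times_{\X(s)}\X(s,b-s)\big)
\times_{\X(a-s)\times\X(b-s)}Y_s,
\]
where $Y_s:=N(m,a-s)\times_{N(m)}N(m,b-s)$. The map $\Z_s\to\Z_s'$ is an affine
bundle modelled on $\ee(V,S)$, followed by a gerbe banded by $\hh(V,S)$.

The kernels \eqref{kernel} are pulled back from $\Z_s'$, and the maps to $N(n)$
and $N(n')$ factor through $Y_s$. By Lemma~\ref{lem:filt}(2) and the projection
formula, we can refine the filtration so that its factors are the transforms
along $\Z'_s$ with kernels $G\otimes B\otimes\psi$ for $\psi\in\Psi^+_s$. By
flat base change, the pushforward of such a kernel to $\X(s)\times Y_s$ is
$\Res^+_sG\otimes\Res^+_sB\otimes\psi$. Its pushforward to $Y_s$ is then the
pullback of $C^+_s(\psi)$, as required.
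\end{proof}

\begin{step}
Both filtrations are finite.
\end{step}

\begin{proof}
There are finitely many $s$. By Lemma~\ref{lem:res}, the weights of
$\Res^+_sG\otimes\Res^+_sB$ are bounded above. By \eqref{weights}, only finitely
many non-zero members of $\Psi^+_s$ have weight above a given bound. So for all
but finitely many $\psi$, the object $\Res^+_sG\otimes\Res^+_sB\otimes\psi$ has
negative weights, and then $C^+_s(\psi)=0$. For the sign $-$ the inequalities
are reversed.
\end{proof}

For $s=0$, each family has the single non-zero member $\OO$, and
$C_0^\pm=G\boxtimes\OO\boxtimes B$. The strata with $s=0$ are open, so they give
the last factors. This proves Theorem~\ref{thm:main}.

\section{Heisenberg relations for quasi-BPS categories}\label{sec:bps}

\subsection{Symmetric quivers}
Assume that the subquiver on $I$ is symmetric, so that
$\langle s,t\rangle=\langle t,s\rangle$. For $\gamma\in\mathbb{R}^I$, let
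$\BPS(a;\gamma)$ consist of the factorizations on $\X(a)$ with underlying sheaf
$\OO\otimes\Gamma$ whose restriction to $\X(s)\times\X(a-s)$ has weights in
\begin{equation}\label{window}
\Big[\gamma\cdot s-\tfrac12\langle s,a-s\rangle,\
\gamma\cdot s+\tfrac12\langle s,a-s\rangle\Big]
\end{equation}
for all $0\leq s\leq a$. These are the weight conditions which define quasi-BPS
categories \cite{PT3}. We use them for both $W$ and $-W$. Let $G^-_s$ and
$G^+_s$ be the weight components of the restriction of $G$ at the left and right
endpoints of \eqref{window}. They are zero if the endpoints are not integers.

Let $G\in\BPS(a;\gamma)$ and $B\in\BPS(b;\beta)$. Define
$\kappa\in\mathbb{R}^I$ by
\[
\kappa\cdot s:=(\gamma+\beta)\cdot s+\tfrac12\langle s,n+n'\rangle.
\]

\begin{thm}\label{thm:sym}
In the notation of Theorem~\ref{thm:main}, the following hold.
\begin{enumerate}
\item If $(\kappa+r')\cdot s<0$, all $C^+_s(\psi)$ vanish. If
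$(\kappa+r')\cdot s=0$, all of them vanish except possibly
\[
\pr_*\big(G^+_s\otimes B^+_s\otimes\det\hh(S,V)\otimes\det\ee(S,V)^\vee\big)
[\langle S,V\rangle].
\]
\item If $(\kappa+r)\cdot s>0$, all $C^-_s(\psi)$ vanish. If
$(\kappa+r)\cdot s=0$, all of them vanish except possibly
\[
\pr_*\big(G^-_s\otimes B^-_s\otimes\det\nn(V,S)\big)[-\langle V,S\rangle].
\]
\end{enumerate}
In particular, if $-r_i<\kappa_i<-r_i'$ for all $i\in I$, then
$E_GF_B\cong F_BE_G$ on $\D(n)$.
\end{thm}

\begin{proof}
For the sign $+$ we have $\langle S,V\rangle=\langle s,n-b+s\rangle+r'\cdot s$.
By Lemma~\ref{lem:res} and \eqref{weights}, the weights of
$\Res^+_sG\otimes\Res_s^+B\otimes\psi$ are at most
\[
(\gamma+\beta)\cdot s+\tfrac12\langle s,a+b-2s\rangle+\langle s,n-b+s\rangle
+r'\cdot s=(\kappa+r')\cdot s.
\]
This bound can be attained only for $i=k=l=0$ and $j=\rk\ee(S,V)$. In that case
the component of this weight is $G_s^+\otimes B_s^+\otimes\psi$. Since $\pr_*$
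only sees weight zero, (1) follows.

For the sign $-$ we have $\langle V,S\rangle=\langle s,n+a-s\rangle+r\cdot s$.
The weights are at least
\[
(\gamma+\beta)\cdot s-\tfrac12\langle s,a+b-2s\rangle+\langle s,n+a-s\rangle
+r\cdot s=(\kappa+r)\cdot s,
\]
and this bound can be attained only for $i=j=k=0$. This gives (2).
\end{proof}

\begin{example}\label{ex:nakajima}
Let $Q$ be obtained from the double of a framed quiver by adding a loop
$\omega_i$ at each $i\in I$. Let $W$ pair $\omega$ with the moment map, and give
$\omega$ degree two. At a critical point, $\omega$ is an endomorphism which
vanishes at $\infty$, so stability forces $\omega=0$. By the Koszul equivalence
\cite{Is}, the graded version of $\D(n)$ is the derived category of
quasi-coherent sheaves on the Nakajima quiver variety.

Theorem~\ref{thm:main} thus gives the double relation on these categories for
all objects of the preprojective categorical Hall algebra. Here $r=r'$. For
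quasi-BPS objects with $\kappa=-r$, Theorem~\ref{thm:sym} shows that each of the
two filtrations has at most one factor for each $s$.
\end{example}

\subsection{The case of $\C^3$}
From now on $Q$ has one vertex in $I$ with three loops, $r=1$, $r'=0$ and
$W=z[x,y]$. Then $\langle s,t\rangle=2st$.

The category $\BPS(a)_{\mu a}$ of \cite{PT1} is $\BPS(a;\mu)$. To see this, let
$\varrho$ be half the sum of the positive roots, and let
$\bar\mu=(\mu,\ldots,\mu)$. The condition imposed in \cite{PT1} on a highest
weight $\chi$ of $\Gamma$ is that $\chi+\varrho$ lie in the convex hull of the
Weyl orbit of $3\varrho+\bar\mu$. This says that $\chi\leq2\varrho+\bar\mu$ in
the dominance order. Equivalently, every weight $(c_1,\ldots,c_a)$ of $\Gamma$
has sum $\mu a$ and satisfies
\begin{equation}\label{partial}
\sum_{i\in J}c_i\leq\mu|J|+|J|(a-|J|)
\quad\text{for all }J\subset\{1,\ldots,a\},
\end{equation}
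which is \eqref{window}.

Let $(S,T')$ be the universal pair on $\X(s)\times\X(a-s)$. As in \cite{PT2},
the \emph{coproduct} of $G\in\BPS(a;\mu)$ is given by
\[
\Delta_sG:=G^+_s\otimes\det\hh(S,T').
\]
It vanishes unless $\mu s\in\mathbb{Z}$. It satisfies the quasi-BPS conditions
of slope $\mu$ on both factors. Indeed, the weights of $G^+_s$ give equality in
\eqref{partial} for the index set $J_0$ of $S$, and one applies \eqref{partial}
to the subsets and to the supersets of $J_0$.

The normal complex of $p\colon N(n,a)\to N(n+a)$ is $\RHom(T,V)[1]$. Its rank
$2an$ is even, and its determinant is $\det\hh(T,V)^{2}$. By Grothendieck
duality, the functors \eqref{normalized} satisfy
\begin{equation}\label{adjoint}
\FF_B(M)=v_*\big(p^*M\otimes B^\vee\otimes\det\hh(T,V)\big),\qquad
(\EE_GM)^\vee\cong\EE_{G^\vee}(M^\vee),
\end{equation}
where $M$ is coherent in the second formula.

For $G\in\BPS(a;\mu)$ and $B\in\BPS(b;\mu)$, let
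$\mathsf{N}_s(G,B)\colon\D(n)\to\D(n')$ be the functor $EF_C$ with
\begin{equation}\label{contraction}
C=\pr_*\big(\Delta_sG\otimes\Delta_s(B^\vee)\big)
\otimes\det\hh(T',V)\otimes\det\hh(U',V).
\end{equation}
Here $(T',V,U')$ is universal on $\X(a-s)\times N(n-b+s)\times\X(b-s)$, and
$\pr$ forgets $\X(s)$. This is the normally ordered product of
Theorem~\ref{thm:heis}(2). If $\Delta_sG=G_1\boxtimes G_2$ and
$\Delta_s(B^\vee)=B_1^\vee\boxtimes B_2^\vee$, then
\[
\mathsf{N}_s(G,B)=\RHom(B_1,G_1)\otimes\EE_{G_2}\FF_{B_2}.
\]

\subsection{Proof of Theorem~\ref{thm:heis}}
Let $V_1$ and $V_2$ be the universal bundles on $N(n)$ and $N(n')$. Put
$G':=G\otimes\det^{-n}$ and $B':=B^\vee\otimes\det^{-n'}$. By
\eqref{normalized} and \eqref{adjoint},
\[
\FF_B\EE_G(M)=(\det V_2)^b\otimes F_{B'}E_{G'}\big((\det V_1)^a\otimes M\big).
\]
We apply Theorems~\ref{thm:main} and~\ref{thm:sym} to $G'$ and $B'$, and twist
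all functors by these two line bundles. We have $\gamma=\mu-n$ and
$\beta=-\nu-n'$, so $\kappa=\mu-\nu$.

In all parts of the theorem, $\kappa+1>0$. Hence the second filtration has only
the factor $s=0$, and the twist of $Z$ is $\FF_B\EE_G$. If $\mu<\nu$, the first
filtration also has only the factor $s=0$. If $\mu=\nu$, it has one factor for
each $s$.

It remains to identify these factors. On $\X(s)\times Y_s$ we have $V_1=V+U'$
and $V_2=V+T'$ in K-theory, and $\ee(S,V)=\hh(S,V)^{\oplus3}$. So, up to an even
shift, the twisted kernel is $G^+_s\otimes(B^\vee)^+_s$ tensored with the
determinant of
\[
\hh(S+T',V+U')+\hh(S+U',V+T')-2\hh(S,V).
\]
The bundles $\hh(T',U')$ and $\hh(U',T')$ are dual, so this determinant equals
\[
\det\hh(S,T')\otimes\det\hh(S,U')\otimes\det\hh(T',V)\otimes\det\hh(U',V).
\]
For $s=0$ and any slopes, the factor is therefore $\EE_G\FF_B$. This proves (1).
For $\mu=\nu$, the factor indexed by $s$ is $\mathsf{N}_s(G,B)$. This proves
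(2).

In the situation of (3), only $s=0$ and $s=d$ satisfy $\mu s\in\mathbb{Z}$. The
factor $s=d$ comes first, and it equals $\RHom(B,G)\otimes\mathrm{id}$. \qed

\begin{example}
Let $a=b=1$, $G=S^k$ and $B=S^l$, with $k,l\in\mathbb{Z}$ arbitrary. The factors
with $s=1$ are tensor products with
$\C[x,y,z]\otimes\psi\otimes\det\hh(S,V)^2$, for those $\psi\in\Psi_1^\pm$ for
which this object has weight $l-k$. Work equivariantly for the torus
$q_1q_2q_3=1$. Write $u$ for the class of $S$ and $v_1,\ldots,v_n$ for the
K-theoretic Chern roots of $V$. The two sums
$\sum_{\psi\in\Psi^\pm_1}[\psi\otimes\det\hh(S,V)^2]$ are the expansions at
$u=\infty$ and at $u=0$ of
\[
\frac{1}{1-u^{-1}}\prod_{j=1}^n\prod_{i=1}^3
\frac{1-q_iv_j/u}{1-q_i^{-1}v_j/u}.
\]
Up to conventions, this is the Cartan current of the MacMahon module of
\cite{FJMM} without the linear factor containing the level. That factor appears
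if one takes $r'=1$.
\end{example}

\subsection{Proof of Corollary~\ref{cor:hw}}
We use the following part of \cite[Theorem~3.2]{PT1}, rewritten by means of
\eqref{assoc}. For any irrational number $c$, the category $\DT(n)$ is generated
by the objects
\[
\EE_{G_1}\cdots\EE_{G_k}(\mathbf1),
\]
where the $G_i$ are quasi-BPS objects of total length $n$ and with slopes
$c<\mu_1<\cdots<\mu_k<c+1$. Further, the functor $G\mapsto\EE_G(\mathbf1)$ is
fully faithful on $\BPS(n)_w$. The shifts of weights in \emph{loc.~cit.} are
produced by the determinant in \eqref{normalized}.

The same statement holds for $-W$, by the substitution $z\mapsto-z$. Duality
negates slopes. So by \eqref{adjoint}, the category $\DT(n)$ is also generated
by the products with \emph{decreasing} slopes in any such interval.

Take the interval $(\mu-\varepsilon,\mu+1-\varepsilon)$ for a small irrational
$\varepsilon>0$. The slopes have denominators at most $n$, so they lie in
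$[\mu,\mu+1)$. Each generator is then of one of two kinds:
\begin{enumerate}
\item[(i)] $\EE_G(\mathbf1)$ with $G\in\BPS(n)_w$;
\item[(ii)] $\EE_B(M')$ with $B$ of slope in $(\mu,\mu+1)$.
\end{enumerate}

Let $\mathcal{A}\subset\D(n)$ be the localizing subcategory generated by the
objects (i). For $B$ of slope in $(\mu,\mu+1)$, Theorem~\ref{thm:heis}(1) gives
\[
\FF_B\EE_G(\mathbf1)\cong\EE_G\FF_B(\mathbf1)=0.
\]
So $\FF_B$ vanishes on $\mathcal{A}$, which proves one implication.

Conversely, suppose that $\FF_BM=0$ for all such $B$. There is an exact triangle
$M_1\to M\to M_2$ with $M_1\in\mathcal{A}$ and $M_2\in\mathcal{A}^\perp$. Then
$\FF_BM_2=0$ for all such $B$. By adjunction, $M_2$ is right orthogonal to the
generators of both kinds, and hence $M_2=0$. Thus $M$ is a compact object of
$\mathcal{A}$. It is therefore a direct summand of an object in the triangulated
subcategory formed by the objects (i). \qed

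\begin{thebibliography}{COZZ}
\bibitem[BFK]{BFK} M.~Ballard, D.~Favero and L.~Katzarkov, \emph{A category of
kernels for equivariant factorizations and its implications for Hodge theory},
Publ. Math. IH\'ES \textbf{120} (2014).
\bibitem[BLM]{BLM} R.~Bezrukavnikov, I.~Losev and X.~Ma, \emph{On the elliptic
Hall category}, arXiv:2610.33992.
\bibitem[CKL]{CKL} S.~Cautis, J.~Kamnitzer and A.~Licata, \emph{Coherent sheaves
on quiver varieties and categorification}, Math. Ann. \textbf{357} (2013).
\bibitem[CL]{CL} S.~Cautis and A.~Licata, \emph{Heisenberg categorification and
Hilbert schemes}, Duke Math. J. \textbf{161} (2012).
\bibitem[COZZ]{COZZ} Y.~Cao, A.~Okounkov, Y.~Zhou and Z.~Zhou, \emph{Stable
envelopes for critical loci}, preprint.
\bibitem[DG]{DG} V.~Drinfeld and D.~Gaitsgory, \emph{On some finiteness
questions for algebraic stacks}, Geom. Funct. Anal. \textbf{23} (2013).
\bibitem[DPS]{DPS} D.-E.~Diaconescu, M.~Porta and F.~Sala, \emph{Cohomological
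Hall algebras, their categorification, and their representations via torsion
pairs}, arXiv:2207.08926.
\bibitem[EP]{EP} A.~Efimov and L.~Positselski, \emph{Coherent analogues of
matrix factorizations and relative singularity categories}, Algebra Number
Theory \textbf{9} (2015).
\bibitem[FJMM]{FJMM} B.~Feigin, M.~Jimbo, T.~Miwa and E.~Mukhin, \emph{Quantum
toroidal $\mathfrak{gl}_1$-algebra: plane partitions}, Kyoto J. Math.
\textbf{52} (2012).
\bibitem[Gre]{Gr} J.~A.~Green, \emph{Hall algebras, hereditary algebras and
quantum groups}, Invent. Math. \textbf{120} (1995).
\bibitem[Gro]{Gro} I.~Grojnowski, \emph{Instantons and affine algebras I}, Math.
Res. Lett. \textbf{3} (1996).
\bibitem[HL]{HL} D.~Halpern-Leistner, \emph{The derived category of a GIT
quotient}, J. Amer. Math. Soc. \textbf{28} (2015).
\bibitem[Is]{Is} M.~U.~Isik, \emph{Equivalence of the derived category of a
variety with a singularity category}, Int. Math. Res. Not. (2013), no.~12.
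\bibitem[Ka]{Ka} M.~Kapranov, \emph{Heisenberg doubles and derived categories},
J. Algebra \textbf{202} (1998).
\bibitem[Kr]{Kr} A.~Krug, \emph{Symmetric quotient stacks and Heisenberg
actions}, Math. Z. \textbf{288} (2018).
\bibitem[MN]{MN} A.~Marian and A.~Negu\c{t}, \emph{Derived categories of Quot
schemes on smooth curves and tautological bundles}, preprint.
\bibitem[Na]{Na} H.~Nakajima, \emph{Heisenberg algebra and Hilbert schemes of
points on projective surfaces}, Ann. of Math. \textbf{145} (1997).
\bibitem[Ne]{Ne} A.~Negu\c{t}, \emph{Shuffle algebras for quivers and
$R$-matrices}, J. Inst. Math. Jussieu \textbf{22} (2023).
\bibitem[Pa]{Pa} T.~P\u{a}durariu, \emph{Categorical and K-theoretic Hall
algebras for quivers with potential}, J. Inst. Math. Jussieu \textbf{22} (2023).
\bibitem[Pr]{Pr} A.~Preygel, \emph{Thom--Sebastiani and duality for matrix
factorizations}, arXiv:1101.5834.
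\bibitem[PT1]{PT1} T.~P\u{a}durariu and Y.~Toda, \emph{Categorical and
K-theoretic Donaldson--Thomas theory of $\C^3$ (part I)}, Duke Math. J.
\textbf{173} (2024).
\bibitem[PT2]{PT2} T.~P\u{a}durariu and Y.~Toda, \emph{Categorical and
K-theoretic Donaldson--Thomas theory of $\C^3$ (part II)}, arXiv:2209.05920.
\bibitem[PT3]{PT3} T.~P\u{a}durariu and Y.~Toda, \emph{Quasi-BPS categories for
symmetric quivers with potential}, arXiv:2309.08425.
\bibitem[Re]{Re} M.~Reineke, \emph{The Harder--Narasimhan system in quantum
groups and cohomology of quiver moduli}, Invent. Math. \textbf{152} (2003).
\bibitem[RSYZ]{RSYZ} M.~Rap\v{c}\'ak, Y.~Soibelman, Y.~Yang and G.~Zhao,
\emph{Cohomological Hall algebras and perverse coherent sheaves on toric
Calabi--Yau 3-folds}, arXiv:2007.13365.
\bibitem[Te]{Te} C.~Teleman, \emph{The quantization conjecture revisited}, Ann.
of Math. \textbf{152} (2000).
\bibitem[VV]{VV} M.~Varagnolo and E.~Vasserot, \emph{Critical convolution
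algebras and quantum loop groups}, arXiv:2302.01418.
\bibitem[Zh]{Zh} Y.~Zhao, \emph{A categorical quantum toroidal action on the
Hilbert schemes}, arXiv:2009.11267.
\end{thebibliography}

\end{document}
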